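# The Erdős–Rothschild problem and error-correcting codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Rothschild asked which $n$-vertex graphs have the most $s$-edge-colourings with no monochromatic $K_{q+1}$. For $s\ge4$, even the exponential growth rate of this maximum was known for only five pairs $(s,q)$. For every $s$ and all sufficiently large $q$, we determine the maximum up to a factor $1+o(1)$ and show that the extremal graphs come from MDS codes. For all $s$ and $q$, we determine the growth rate up to an error exponentially small in $s$, and show that extremal graphs contain cliques of size exponential in $s$. We also solve the triangle problem for 8, 23 and 24 colours and the $K_4$ problem for 11 and 12 colours, where the answers come from the Hamming and Golay codes.

## 1. Introduction

Fix integers $s,q\ge2$. An $s$-edge-colouring is *valid* if it has no monochromatic $K_{q+1}$. Let $F(n)$ be the largest number of valid colourings of an $n$-vertex graph, and call graphs attaining it *extremal*. The problem of finding $F(n)$ goes back to Erdős and Rothschild [9]. Logarithms are natural, and $T_r(n)$ is the $r$-partite Turán graph. By [1], the limit
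$$Q=Q(s,q)=\lim_{n\to\infty}\frac{\log F(n)}{n^2/2}$$
exists.

### Previous results

For $s\in\{2,3\}$ and large $n$, the unique extremal graph is $T_q(n)$. This is due to Yuster [19] for $s=q=2$ and to Alon, Balogh, Keevash and Sudakov [1] in general. For $s\ge4$, the value of $Q$ was known in five cases:

- $K_3$ and $K_4$ with four colours ([1]; exact results by Pikhurko and Yilma [18]);
- $K_3$ with five and six colours (Botler et al. [5]);
- $K_3$ with seven colours (Pikhurko and Staden [16]).

In general, [1] gives $e^Q=(1+o(1))s(1-1/q)$ as $\max(s,q)\to\infty$.

The variant forbidding two-coloured triangles was solved for $s\le26$ by Hoppen, Lefmann and Schmidt [12], and for all $s$ by Gupta, Pehova, Powierski and Staden [11]. The latter authors note that for the original problem there is no general conjecture.

### New results

For $1\le j\le s-1$ put
$$w_j=\binom sj\sum_{i=0}^j(-1)^{j-i+1}\binom ji\log(s-i).$$
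Let $t=t(s)$ be the least integer with $w_1+\dots+w_t>\log s$. It exists by Lemma 8. For $s=2,\dots,12$ its values are $1,1,2,2,3,3,4,4,4,5,5$. Define
$$U(s,q)=\log s-\sum_{j<t}\frac{w_j}{q^j}-\frac1{q^t}\Big(\log s-\sum_{j<t}w_j\Big).$$

Call $(s,q)$ **$r$-rigid** if the following hold for all sufficiently large $n$:

- every extremal graph is complete $r$-partite, with parts of size $n/r+O(1)$;
- if $r\mid n$, then $T_r(n)$ is the unique extremal graph;
- $F(n)=(C_n+o(1))e^{Qn^2/2}$, where $C_n>0$ depends only on $s$, $q$ and $n\bmod r$.

A formula for $C_n$ is given in (5).

**Theorem 1.** *For all $s,q\ge2$ we have $Q(s,q)\le U(s,q)$. Equality holds if and only if there is a set of $q^t$ words in $[q]^s$, any two of which agree in fewer than $t$ coordinates (an MDS code). In that case $(s,q)$ is $q^t$-rigid.*

Extended Reed–Solomon codes provide such a set for every prime power $q\ge s-1$ [14]. Such a set also exists for every $q\ge q_0(s)$. Indeed, it is a decomposition of the complete $s$-partite $t$-uniform hypergraph with parts of size $q$ into $s$-vertex cliques, and this exists by [13, Theorem 1.7].

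So **Theorem 1 solves the problem for every number of colours and all sufficiently large cliques.**

For example, when $s=4$ the code is a pair of orthogonal Latin squares, which exists exactly when $q\ne2,6$ [4]. For all these $q$, extremal graphs have $q^2$ parts and
$$Q(4,q)=\log4-\frac4q\log\frac43-\frac1{q^2}\log\frac{81}{64}.$$

The next theorem needs no assumption on the existence of codes. Put $f(d)=\log\max(d,1)$, and let $d(x,y)$ denote Hamming distance.

**Theorem 2.** *We have $t(s)/s\to1-\exp(-e^{-\gamma})=0.4296\ldots$, where $\gamma$ is Euler's constant. For all $s,q\ge2$:*

1. $0\le Q(s,q)-\mathbb E f(\mathrm{Bin}(s,1-1/q))\le3q^{-t}$.
2. *For large $n$, every extremal graph has clique number at least $q^{t-1}/s$.*
3. *If $s$ exceeds an absolute constant, then $Q(s,q)$ is the maximum of $\sum_{x,y}\mu(x)\mu(y)f(d(x,y))$ over probability measures $\mu$ on $[q]^s$.*

**Theorem 3.** *Each pair below is $r$-rigid, with the stated value of $Q$.*

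| clique | $s$ | code | $r$ | $rQ$ |
|---|---|---|---|---|
| $K_3$ | 8 | Hamming $[8,4,4]_2$ | 16 | $14\log4+\log8$ |
| $K_3$ | 23 | Golay $[23,11,8]_2$ | 2048 | $506\log8+1288\log12+253\log16$ |
| $K_3$ | 24 | Golay $[24,12,8]_2$ | 4096 | $759\log8+2576\log12+759\log16+\log24$ |
| $K_4$ | 11 | Golay $[11,5,6]_3$ | 243 | $132\log6+110\log9$ |
| $K_4$ | 12 | Golay $[12,6,6]_3$ | 729 | $264\log6+440\log9+24\log12$ |

For triangles, Pikhurko and Staden [16] asked whether $T_{4\ell}(n)$ is the unique extremal graph for $s=4\ell-1$, and whether $T_{4\ell-4}(n)$ or $T_{4\ell}(n)$ is extremal for $4\ell-4\le s\le4\ell-2$. Theorem 2 answers both questions negatively for all large $\ell$. By Theorem 3, the pattern already fails in the first open case, $s=8$.

We do not determine $Q$ exactly for all pairs, nor the $O(1)$ terms in the part sizes when $r\nmid n$.

### Method

If every colour class is $q$-partite, the problem becomes an energy problem for codes. Delsarte's linear programming method [8] then applies, in the forms developed by Ashikhmin and Barg [2] and Cohn and Zhao [6].

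The difficulty is that colour classes need not be $q$-partite, and then Delsarte's inequalities can fail. We bound this failure linearly in the Turán deficits of the colour classes. The constants are small enough that the deficit always costs more than the failure gains. Conlon, Fox, Pham and Zhao [7] used Turán stability in a related way to compare set-colouring Ramsey numbers with codes.

## 2. Templates

A *template* consists of a finite set $V$, a probability measure $\mu$ on $V$ with full support, and $K_{q+1}$-free graphs $G_1,\dots,G_s$ on $V$. The *list* of a pair $xy$ is $\{c:xy\in G_c\}$. Its size is $D(x,y)$, and $D(x,x)=0$. In expectations, $x$ and $y$ are independent with law $\mu$.

The *value* of the template is $\mathrm{val}=\mathbb Ef(D(x,y))$. In a *code template*, $V\subseteq[q]^s$ and $xy\in G_c$ exactly when $x_c\ne y_c$.

We use two published results.

**Theorem A** (Pikhurko, Staden and Yilma [17]). *The maximum value of a template is $Q$. It is attained by a template with $D(x,y)\ge2$ for all $x\ne y$.*

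No bound on $|V|$ is needed here. If $x\neq y$ and $D(x,y)\le1$, the value is linear as weight moves between $x$ and $y$, so one of them can be removed without loss.

Call a template *optimal* if it has value $Q$ and $D(x,y)\ge2$ for all $x\ne y$. The *strong extension property* is the following statement. Whenever a new vertex $v$ is joined to an optimal template so that all colours remain $K_{q+1}$-free and $\mathbb E_xf(D(v,x))=Q$, there is $z\in V$ such that $vz$ has empty list and $vx$ has the same list as $zx$ for every $x\in V\setminus\{z\}$.

**Theorem B** (a special case of Pikhurko and Staden [16, Theorem 1.6]). *Suppose that the strong extension property holds, and that every optimal template has $r$ vertices and uniform weights. Then for large $n$ every extremal graph is complete $r$-partite with parts of size $n/r+o(n)$. All but an $o(1)$ proportion of its valid colourings follow some optimal template on the set of parts, meaning that each edge gets a colour from the corresponding list.*

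## 3. Common non-edges of clique-free graphs

Fix a template. For $S\subseteq[s]$, let $H_S(x,y)$ be the indicator that $xy$ lies in no $G_c$ with $c\in S$. In particular $H_S(x,x)=1$. Put $h_S=\mathbb EH_S(x,y)$.

The Motzkin–Straus theorem [15] says that if $\bigcup_{c\in S}G_c$ has clique number at most $\omega$ on the support of a function $\varphi\ge0$, then
$$\mathbb E[H_S(x,y)\varphi(x)\varphi(y)]\ge(\mathbb E\varphi)^2/\omega.\tag{1}$$
Thus $h_{\{c\}}=(1+\varepsilon_c)/q$ for some $\varepsilon_c\ge0$, the *deficit* of $G_c$. Put $\kappa=\max(2,q-1)$.

**Lemma 4.** *A $K_{q+1}$-free graph of deficit $\varepsilon$ has a $q$-colourable induced subgraph on a set $W$ with $\mu(W)^2\ge1-\kappa\varepsilon$. For $q=2$ we may also require $\mu(W)\ge1-\varepsilon$.*

*Proof.* First let $q=2$, and write $\deg(x)=\mu(N(x))$. If there are no edges, take $W=V$. Otherwise choose an edge $xy$ with probability proportional to $\mu(x)\mu(y)$. The mean of $\deg(x)+\deg(y)$ is
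$$2\,\mathbb E[\deg^2]/\mathbb E[\deg]\ge2\,\mathbb E[\deg]=1-\varepsilon.$$
The sets $N(x)$ and $N(y)$ are disjoint and independent, so $W=N(x)\cup N(y)$ works for some edge. Also $\mu(W)^2\ge2\mu(W)-1\ge1-2\varepsilon$.

Now let $q\ge3$. We choose a clique greedily, as in [3]. Let $h(x)$ be the weight of the non-neighbours of $x$ in the whole graph, including $x$ itself. At step $i$, choose a remaining vertex $v_i$ minimising $h$, and remove its remaining non-neighbours. Let $a_i$ be the weight removed.

The $v_i$ form a clique, so there are at most $q$ steps. We have $\sum a_i=1$, $a_i\le h(v_i)$, and
$$(1+\varepsilon)/q\ge\sum_ia_ih(v_i)\ge\sum_i a_i^2.$$
If there are fewer than $q$ steps, this gives $\varepsilon\ge1/(q-1)$, and $W=\emptyset$ suffices.

Otherwise, let $W_i$ consist of the vertices whose only non-neighbour among $v_1,\dots,v_q$ is $v_i$. Each $W_i$ is independent, since an edge in it would complete a $K_{q+1}$. Put $W=\bigcup W_i$ and $b=1-\mu(W)$. Every vertex outside $W$ has at least two non-neighbours in the clique, so
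$$\sum_i(h(v_i)-a_i)=\sum_ih(v_i)-1\ge b.$$
Write $\min a_i=(1-\eta)/q$ with $0\le\eta\le1$. Cauchy–Schwarz on the other $q-1$ weights gives $q\sum a_i^2\ge1+\eta^2/(q-1)$. Hence
$$\varepsilon\ge q\sum a_i^2-1+q\sum a_i(h(v_i)-a_i)\ge\frac{\eta^2}{q-1}+(1-\eta)b.$$
Since $q-1\ge2$,
$$(q-1)\varepsilon\ge\eta^2+2(1-\eta)b=(\eta-b)^2+1-(1-b)^2\ge1-\mu(W)^2.\qquad\square$$

For $j\ge2$ define
$$\lambda_j=\begin{cases}(q-1)(1-1/j)&q\ge3,\\ 1/2&q=2,\ j=2,\\ \max\{1,\,2-2/\sqrt j\}&q=2,\ j\ge3.\end{cases}$$

**Lemma 5.** *If $|S|=j\ge2$ and $c_0\in S$, then*
$$q^jh_S\ge1-\kappa\sum_{c\in S\setminus\{c_0\}}\varepsilon_c,\tag{2}$$
$$q^jh_S\ge1-\lambda_j\sum_{c\in S}\varepsilon_c.\tag{3}$$

*Proof.* Let $W_c$ be the set given by Lemma 4 for $G_c$, and put $W=\bigcap_{c\in S\setminus\{c_0\}}W_c$. Then $W$ splits into $q^{j-1}$ cells, each independent in all colours of $S\setminus\{c_0\}$. A clique of $\bigcup_{c\in S}G_c$ has at most $q$ vertices in each cell. By (1) and the union bound,
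$$q^jh_S\ge\mathbb P(x,y\in W)\ge1-\sum_{c\in S\setminus\{c_0\}}(1-\mu(W_c)^2).$$
This proves (2). Averaging over $c_0$ proves (3) for $q\ge3$.

*The case $q=2$, $j\ge3$.* Let $\nu(x)$ count the $c\in S$ with $x\notin W_c$, so that $\mathbb E\nu\le\sum_{c\in S}\varepsilon_c$. For $c\in S$ define
$$\varphi_c(x)=\begin{cases}j^{-1/2}&\nu(x)=0,\\1&\nu(x)=1\text{ and }x\notin W_c,\\0&\text{otherwise.}\end{cases}$$
On the support of $\varphi_c$, all colours of $S\setminus\{c\}$ are bipartite. So, as above, (1) applies with $\omega=2^j$. Also $\sum_c\varphi_c(x)^2\le1$, and hence $\sum_c\varphi_c(x)\varphi_c(y)\le1$. With $\psi=j^{-1/2}\sum_c\varphi_c$, we obtain
$$2^jh_S\ge\sum_c(\mathbb E\varphi_c)^2\ge(\mathbb E\psi)^2\ge2\mathbb E\psi-1.$$
The function $\psi$ equals $1$, $j^{-1/2}$ or $0$ according as $\nu=0$, $\nu=1$ or $\nu\ge2$. In each case $2\psi-1\ge1-\lambda_j\nu$, which gives (3).

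*The case $q=2$, $S=\{1,2\}$.* Put $M=4H_S+H_{\{1\}}+H_{\{2\}}$. Inequality (3) says that $\mu^{\mathsf T}M\mu\ge2$. Choose a probability vector $\mu$ minimising this form, with smallest possible support.

If two support vertices are joined in neither colour, the form is linear as weight moves between them, and the support can be reduced. So every pair in the support has a colour. Since $R(3,3)=6$, the support has at most five vertices.

Call a pair *double* if it has both colours. Double pairs in the support form a matching, because if $xy$ and $xz$ are double then $yz$ has no colour. Therefore
$$\mu^{\mathsf T}M\mu=1+5\sum_x\mu(x)^2-2\sum_{\{x,y\}\text{ double}}\mu(x)\mu(y)\ge1+4\sum_x\mu(x)^2.$$
This is at least 2 if the support has at most four vertices.

On five vertices there is no double pair. Such a pair could be assigned either colour, whereas every 2-colouring of $K_5$ without a monochromatic triangle has five edges of each colour. So the form is $1+5\sum\mu(x)^2\ge2$. ∎

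## 4. A linear programming bound for all templates

A *majorant* is a polynomial $p$ of degree $k$, with $1\le k\le s$, such that $p(0)=0$ and $p(d)\ge\log d$ for $d\in[s]$. Put
$$Z=\{d\in\{0,\dots,s\}:p(d)=f(d)\},\qquad B(p)=\mathbb E\,p(\mathrm{Bin}(s,1-1/q)).$$
Define $u_1,\dots,u_k$ by
$$p(s-a)=p(s)-\sum_{j=1}^ku_j\binom aj\Big/\binom sj.$$
Then $B(p)=p(s)-\sum_ju_jq^{-j}$.

Let $\bar h_j$ be the average of $h_S$ over the $j$-sets $S$, and let $\bar\varepsilon$ be the average deficit. Since $\binom{s-D}j=\sum_{|S|=j}H_S$, every template satisfies
$$\mathrm{val}\le\mathbb Ep(D)=B(p)-\sum_{j=1}^ku_j(\bar h_j-q^{-j}).\tag{4}$$

A measure on $[q]^s$ is *$k$-wise uniform* if its projection to any $k$ coordinates is uniform. A template is *$p$-tight* if it is a code template, $\mu$ is $k$-wise uniform, and all distances between its vertices lie in $Z$. Such a template has value $B(p)$.

**Proposition 6.** *Suppose that $u_1,\dots,u_k>0$ and*
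$$\sigma:=u_1-\sum_{j=2}^kju_j\lambda_jq^{1-j}>0.$$
*Then every template has $\mathrm{val}\le B(p)-\sigma\bar\varepsilon/q$. Moreover, $Q=B(p)$ if and only if a $p$-tight template exists, and in that case every optimal template is $p$-tight.*

*Proof.* We have $\bar h_1-1/q=\bar\varepsilon/q$, and (3) gives $\bar h_j-q^{-j}\ge-j\lambda_jq^{-j}\bar\varepsilon$ for $j\ge2$. Substituting into (4) proves the bound. So $Q=B(p)$ if a $p$-tight template exists.

Conversely, suppose an optimal template has value $B(p)$. Then all deficits vanish. By Lemma 4 each $G_c$ is $q$-partite, and deficit zero forces it to be complete $q$-partite. Label each vertex by its $s$ classes. The labels are distinct because $D\ge2$, so we have a code template.

Now $h_S$ is the sum of the squared masses of the projection of $\mu$ to $[q]^S$. Thus $h_S\ge q^{-|S|}$, with equality only for a uniform projection. Hence (4) forces $\mu$ to be $k$-wise uniform and all distances to lie in $Z$. ∎

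**Proposition 7.** *Let $p$ be any majorant of degree $k$ with $|Z|\le k+1$, and suppose every optimal template is $p$-tight. Then all optimal templates have uniform weights and the same number $r$ of vertices, and $(s,q)$ is $r$-rigid.*

*Proof.* Take an optimal template and a word $z\in[q]^s$. For $x\sim\mu$, the distance $d(z,x)$ has the same moments of orders $0,\dots,k$ as $\mathrm{Bin}(s,1-1/q)$. If it takes values only in $Z$, these moments determine its law, since $|Z|\le k+1$. In particular they determine $\mathbb P(d(z,x)=0)=\mu(z)$.

This applies to every vertex of every optimal template, so all these vertices have the same weight $1/r$. It also shows that any word whose distances to $V$ all lie in $Z$ belongs to $V$.

*Strong extension.* Add a vertex $v$ with $\mathbb E_xf(D(v,x))=Q$. In each colour $c$ there is a class $z_c$ in which $v$ has no neighbour, as otherwise there is a $K_{q+1}$. For the resulting word $z$, the list of $vx$ is contained in $\{c:z_c\ne x_c\}$. Hence
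$$Q=\mathbb E_xf(D(v,x))\le\mathbb E_xf(d(z,x))\le\mathbb E_xp(d(z,x))=B(p)=Q.$$
All distances from $z$ to $V$ therefore lie in $Z$, so $z\in V$. The list of $vz$ is empty. For $x\ne z$ we have $d(z,x)\ge2$, so equality forces $vx$ and $zx$ to have the same list. Thus Theorem B applies.

*Counting.* Let $\mathcal P$ be the finite set of optimal templates on $[r]$. For $P\in\mathcal P$, let $M_P$ be the matrix $(f(D(i,j)))$. The uniform vector is the unique maximiser of $\alpha^{\mathsf T}M_P\alpha$ in the open simplex. Hence $M_P\mathbf 1=rQ\mathbf 1$, and $M_P$ is negative definite on $\mathbf 1^\perp$.

Consider a complete $r$-partite graph with parts of size $n/r+\delta_i$, where $\delta=o(n)$. Exactly $\exp(Qn^2/2+\delta^{\mathsf T}M_P\delta/2)$ of its colourings follow $P$. Almost all of them use every colour of every list, and so determine $P$. The number of colourings following some member of $\mathcal P$ is therefore $(1+o(1))\Psi(\delta)e^{Qn^2/2}$, where we define
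$$\Psi(\delta)=\sum_{P\in\mathcal P}e^{\delta^{\mathsf T}M_P\delta/2},\qquad C_n=\max\Big\{\Psi(\delta):\delta\perp\mathbf 1,\ \delta+\tfrac nr\mathbf 1\in\mathbb Z^r\Big\}.\tag{5}$$
By Theorem B, an extremal graph has $\Psi(\delta)=C_n-o(1)$, and $F(n)=(C_n+o(1))e^{Qn^2/2}$. Since $\Psi$ tends to 0 at infinity, $\delta=O(1)$. If $r\mid n$, then $\delta=0$ is the unique maximiser in (5), so $\delta=0$ for large $n$. ∎

## 5. Proof of Theorem 1

The number $w_j/\binom sj$ is the $j$th forward difference of $a\mapsto-\log(s-a)$ at 0. Newton's formula gives
$$\log(s-a)=\log s-\sum_{j=1}^{s-1}w_j\binom aj\Big/\binom sj\qquad(a=0,\dots,s-1).\tag{6}$$

**Lemma 8.**

- (a) $1+\frac j{2s}\le jw_j\le1+\frac j{2(s-j)}$.
- (b) $t\le s/2$.
- (c) $w_1+\dots+w_{t-1}<\log s$.
- (d) $t/s\to1-\exp(-e^{-\gamma})$.

*Proof.* (a) Taking differences in $\log\frac s{s-a}=\int_0^\infty e^{-sx}(e^{ax}-1)\frac{dx}x$ gives
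$$w_j=\binom sj\int_0^\infty e^{-sx}(e^x-1)^j\,\frac{dx}x.\tag{7}$$
Thus $jw_j=\mathbb E[(e^X-1)/X]$, where $X$ is the $j$th smallest of $s$ independent exponential variables of mean 1. This $X$ is distributed as a sum of independent exponentials with rates $s,\dots,s-j+1$. So $\mathbb EX\ge j/s$ and $\mathbb Ee^X=s/(s-j)$. Now use
$$1+x/2\le(e^x-1)/x\le(1+e^x)/2.$$

(b) Let $m=\lfloor s/2\rfloor\ge s/3$. By (a) and the bound $\sum_{j\le m}1/j>\gamma+\log(m+\frac12)$,
$$\sum_{j\le m}w_j>\gamma+\log(s/2)+\tfrac16>\log s.$$

(c) We must exclude $\sum_{j\le m}w_j=\log s$ with $m=t-1\ge1$. By (6), this would mean that the polynomial interpolating $\log$ at $s-m,\dots,s$ vanishes at 0. Lagrange's formula would then give a linear relation among $\log(s-m),\dots,\log s$ with all coefficients rational and nonzero.

This is impossible, because some prime divides exactly one of $s-m,\dots,s$. If $s-m>m+1$, Sylvester's theorem gives a prime greater than $m+1$ dividing their product. Otherwise, Bertrand's postulate gives a prime in $(s/2,s]$.

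(d) Let $N_x\sim\mathrm{Bin}(s,1-e^{-x})$ and fix $0<\alpha<1$. By (7) and $\log s=\int_0^\infty(e^{-x}-e^{-sx})\frac{dx}x$,
$$\sum_{j\le\alpha s}w_j-\log s=\int_0^\infty\big(\mathbb P(N_x\le\alpha s)-e^{-x}\big)\frac{dx}x.$$
Markov's inequality gives $\mathbb P(N_x>\alpha s)\le x/\alpha$ and $\mathbb P(N_x\le\alpha s)\le e^{-x}/(1-\alpha)$, so dominated convergence applies. With $x_0=-\log(1-\alpha)$, the limit is
$$\int_0^\infty(\mathbf 1_{x<x_0}-e^{-x})\frac{dx}x=\gamma+\log x_0.$$
This changes sign at $x_0=e^{-\gamma}$. ∎

*Proof of Theorem 1.* Define a polynomial $p$ of degree $t$ by
$$p(s)=\log s,\qquad u_j=w_j\ \ (j<t),\qquad u_t=\log s-\sum_{j<t}w_j.\tag{8}$$
Then $p(0)=0$ and $B(p)=U(s,q)$. By Lemma 8(c) and the definition of $t$, we have $0<u_t<w_t$.

Comparison with (6) shows that $p$ is a majorant with $Z=\{0\}\cup\{s-t+1,\dots,s\}$. So $|Z|=t+1$, and the $p$-tight templates are exactly the uniformly weighted MDS codes of size $q^t$. Their distinct words have distance at least $s-t+1\ge2$.

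By Propositions 6 and 7, it remains to prove $\sigma>0$. We show that
$$\sigma>1/50.\tag{9}$$
If $t=1$, then $\sigma=\log s$. Otherwise $u_1>1$, and Lemma 8 gives $ju_j\le3/2$ for all $j\le t$. Write $\sigma=u_1-\Sigma$.

For $q\ge3$, the numbers $(q-1)q^{1-j}$ with $j\ge2$ form a probability distribution of mean $2+1/(q-1)\le5/2$. By concavity of $1-1/j$,
$$\Sigma\le\tfrac32(1-\tfrac25)=0.9.$$

For $q=2$, the numbers $\lambda_j2^{1-j}$ for $j=2,3,4$ are $\frac14,\frac14,\frac18$. So $\Sigma\le15/16$ if $t\le4$. If $t\ge5$, then $s\ge10$. Concavity gives $\sum_{j\ge5}\lambda_j2^{1-j}\le\frac14(1-6^{-1/2})<0.15$, and Lemma 8(a) gives
$$\Sigma\le\tfrac98\cdot\tfrac14+\tfrac{17}{14}\cdot\tfrac14+\tfrac43\cdot\tfrac18+\tfrac32\cdot0.15<0.98.\qquad\square$$

## 6. Proof of Theorem 2

The limit of $t/s$ is Lemma 8(d). In this section $p$ is the majorant (8).

**Part 1.** The uniform code template on all of $[q]^s$ has value $B_0=\mathbb Ef(\mathrm{Bin}(s,1-1/q))$. So $B_0\le Q\le U$. At $a=s$ the right side of (6) is negative, so it is at most $f(s-a)$ for all $0\le a\le s$. Since $w_j\le3/2$ by Lemma 8(a),
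$$B_0\ge\log s-\sum_{j<s}w_jq^{-j}\ge U-\tfrac32\sum_{j\ge t}q^{-j}\ge U-3q^{-t}.\tag{10}$$

**Part 2.** An extremal graph has at least as many edges as $T_q(n)$, so it contains $K_q$ for large $n$. We may therefore assume $t\ge3$.

Suppose that there are arbitrarily large $K_{\omega+1}$-free extremal graphs, and fix $\eta>0$. We use the standard regularity count (see [1] or [12, Section 3]). The multicolour regularity lemma assigns a cluster template to each valid colouring. For large $n$, the number of valid colourings is at most $\exp((\mathrm{val}+\eta)n^2/2)$ for the best of these templates. By the embedding lemma, the union of its colour classes is $K_{\omega+1}$-free.

We obtain a template with $\mathrm{val}\ge Q-2\eta$ and, by (1), $\bar h_{t-1}\ge1/\omega$. By (3) and (9), the terms with $j\ne t-1$ in the sum in (4) have nonnegative total. Letting $\eta\to0$ and using (10) gives
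$$w_{t-1}(1/\omega-q^{1-t})\le U-Q\le3q^{-t}.$$
Since $w_{t-1}\ge1/(t-1)$ and $t\le s/2$, it follows that $1/\omega\le sq^{1-t}$.

**Part 3.** We need a stability estimate of the type introduced by Erdős, Győri and Simonovits [10]. Give each unordered pair $xy$ the weight $\mu(x)\mu(y)$.

For a $K_{q+1}$-free graph of deficit $\varepsilon$, choose a partition $V_1,\dots,V_q$ minimising the weight $\beta$ of edges inside classes. Let $m$ be the weight of the *missing* pairs, that is, non-edges between different classes. Counting non-edges shows that
$$\xi:=m+\tfrac12\sum_i(\mu(V_i)-1/q)^2=\frac{\varepsilon}{2q}+\beta.\tag{11}$$
Lemma 4 gives $\beta\le(1-\mu(W)^2)/2\le\kappa\varepsilon/2$.

**Lemma 9.** *If $m=0$, then $\beta=0$. If $m>0$ and $\sqrt{3\xi}<1/q$, then $\rho=\beta/m$ satisfies*
$$\rho\le\frac{\sqrt\xi}{1/q-\sqrt{3\xi}}\,\min\{2,\,1+2\rho^2\}.$$

*Proof.* Take subsets of distinct classes, each of weight greater than $\sqrt m$. They contain a clique with one vertex in each subset, since a random choice of one vertex from each has fewer than one missing pair in expectation.

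Let $b(x)$ be the weight of the neighbours of $x$ in its own class. Let $m(x)$ be the weight of its non-neighbours in other classes. By minimality of $\beta$, the neighbours of $x$ have weight at least $b(x)$ in every class. Since there is no $K_{q+1}$, we get $b(x)\le\sqrt m$. This settles the case $m=0$.

Let $xy$ be an edge inside a class. In some other class, the common neighbours of $x$ and $y$ have weight at most $\sqrt m$. Therefore
$$m(x)+m(y)\ge\min_i\mu(V_i)-\sqrt m\ge1/q-\sqrt{2(\xi-m)}-\sqrt m\ge1/q-\sqrt{3\xi}.$$
Summing over these edges with their weights gives
$$\beta(1/q-\sqrt{3\xi})\le\sum_x\mu(x)b(x)m(x)=\sum_{xy\text{ missing}}\mu(x)\mu(y)(b(x)+b(y)).$$
The right side is at most $2m^{3/2}$. It is also at most $m^{3/2}+2\beta^2/\sqrt m$, because $b(x)+b(y)\le\sqrt m+b(x)b(y)/\sqrt m$ and $\mathbb Eb=2\beta$. Divide by $m$ and use $m\le\xi$. ∎

Now take an optimal template. Proposition 6, (9) and (10) give $\varepsilon_c\le s\bar\varepsilon\le150sq^{1-t}$ for every $c$. By (11), each colour satisfies
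$$q^2\xi\le q^3\varepsilon_c\le150sq^{4-t}.$$
By Lemma 8(d), this is exponentially small in $s$, uniformly in $q$. So for $s$ above an absolute constant, Lemma 9 gives $\beta<m/s$ whenever $m>0$.

Suppose $m>0$, and replace $G_c$ by the complete multipartite graph on $V_1,\dots,V_q$. Each added edge raises $f(D)$ by at least $1/s$, because $2\le D\le s-1$ on that pair. Each deleted edge lowers $f(D)$ by at most $\log2$. The value increases, a contradiction.

So $m=\beta=0$ in every colour, and **every optimal template is a code template**. ∎

## 7. Proof of Theorem 3

We use the standard weight distributions and dual distances of the five codes [14]. The weight distributions are displayed in the last column of the table in Theorem 3. For $s=8,11,12,23,24$, the uniform measure on the code is $k$-wise uniform with $k=3,4,5,6,7$ respectively.

The decimals below are evaluations of explicit finite expressions. Theorems 1 and 2 do not depend on them.

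### 7.1 Triangles with eight colours

Take $p(d)=d(20-d)(\log2)/32$. Comparing $2^{d(20-d)}$ with $d^{32}$ shows that $p$ is a majorant with $Z=\{0,4,8\}$. Here $u_1=\frac54\log2$ and $u_2=\frac74\log2$, so $\sigma=u_1-u_2/2>0$. The Hamming code is $p$-tight, and Propositions 6 and 7 apply.

### 7.2 The ternary Golay codes

For a set $Y$ of positive integers, let $I$ be the polynomial interpolating $(\log d)/d$ on $Y$. Given a further polynomial $L$, put
$$\Pi(d)=\prod_{y\in Y}(d-y),\qquad\Gamma(d)=\frac{(\log d)/d-I(d)}{\Pi(d)},\qquad p(d)=d\big(I(d)+L(d)\Pi(d)\big).$$
If $(L-\Gamma)\Pi>0$ on $[s]\setminus Y$, then $p$ is a majorant with $Z=\{0\}\cup(Y\cap[s])$.

Take $Y=\{6,9,12\}$ and $L=-53\cdot10^{-6}$. The sign condition follows from these values:

| $d$ | 1 | 2 | 3 | 4 | 5 | 7 | 8 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|---|
| $10^6\Gamma$ | 973 | 185 | 26.8 | −24.2 | −43.7 | −53.9 | −54.1 | −51.6 | −49.8 |

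The polynomial $p$ has degree 4. To two decimals, $(u_1,\dots,u_4)$ is $(1.05,0.55,0.38,0.42)$ for $s=11$ and $(1.04,0.59,0.23,0.63)$ for $s=12$. In both cases
$$\sigma=u_1-\tfrac23u_2-\tfrac49u_3-\tfrac29u_4>0.3.$$
The codes are $p$-tight, and Propositions 6 and 7 apply.

### 7.3 The binary Golay codes

Let $s\in\{23,24\}$. In the same construction take $Y=\{8,12,16,24\}$ and $L(d)=(1578-44d)10^{-9}$. The sign condition follows from these values:

| $d$ | sign of $\Pi$ | $10^9\Gamma(d)$ |
|---|---|---|
| 1 to 6 | + | all below 1268 |
| 7 | + | 1269.4 |
| 9, 10, 11 | − | 1194.3, 1145.1, 1095.3 |
| 13, 14, 15 | + | 1000.8, 957.4, 916.9 |
| 17 to 23 | − | 844, 811, 781, 752, 726, 701, 677 |

So $p$ is a majorant of degree 6, and the Golay code is $p$-tight. Here Proposition 6 does not apply. We show directly that every optimal template is $p$-tight, after which Proposition 7 finishes the proof.

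*Step 1: all deficits are small.* In this step, $u_j$ denotes the coefficients (8). We have $t=10$ for both values of $s$, and to four decimals:

| $s$ | $u_1,\dots,u_{10}$ |
|---|---|
| 23 | 1.0224, .5233, .3576, .2753, .2264, .1944, .1719, .1557, .1435, .0651 |
| 24 | 1.0214, .5222, .3564, .2741, .2251, .1929, .1703, .1539, .1415, .1202 |

For $s=23$ we have $U\approx2.4191755$, and the code has value $\approx2.4190538$. For $s=24$ the two numbers are $2.4627240$ and $2.4626437$. Hence $U-Q$ is less than $1.22\cdot10^{-4}$ and $8.1\cdot10^{-5}$ respectively.

Fix an optimal template and a colour $c_0$. In (4) for the majorant (8), bound the terms with $j\ge2$ using (2) for sets containing $c_0$ and (3) for the others. This gives
$$2s(U-Q)\ge u_1\varepsilon_{c_0}+\Big[u_1-\sum_{j=2}^{10}ju_j2^{1-j}\Big(\lambda_j+\frac{j-1}{s-1}(2-\lambda_j)\Big)\Big]\sum_{c\ne c_0}\varepsilon_c.$$
The sum over $j$ is below $0.95$ in both cases, so the bracket is positive. Thus every deficit is below $0.0055$ for $s=23$, and below $0.004$ for $s=24$.

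*Step 2: making the colours bipartite.* Apply Lemma 9 to a colour with $m>0$. Initially $\xi\le5\varepsilon/4<0.0069$, which gives $\rho<1/2$. Whenever $\rho\le\rho_0<1$, (11) and Lemma 9 give
$$\xi\le\frac{\varepsilon}{4(1-\rho_0)},\qquad\rho\le\frac{\sqrt\xi\,(1+2\rho_0^2)}{1/2-\sqrt{3\xi}}.$$
With $\varepsilon<0.0055$, successive applications give $\rho<0.2$, then $\rho<0.11$, then $\rho<0.094$. For $s=24$, one more application with $\varepsilon<0.004$ gives $\rho<0.08$.

Expanding the degree 6 majorant in $y=12-d$ gives, with rounded coefficients,
$$\begin{aligned}\log12-p(d)={}&0.08334066\,y+0.003464512\,y^2+0.000189621\,y^3\\&+1.2809\cdot10^{-5}y^4+1.05\cdot10^{-6}y^5+4.4\cdot10^{-8}y^6.\end{aligned}\tag{12}$$
The increments $p(d)-p(d-1)$ lie in $(0.044,0.463)$ for $1\le d\le23$, and the increment at $d=24$ lies in $(0.039,0.04)$.

Replace the colour classes, one at a time, by the complete bipartite graphs on their minimising partitions. Since
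$$0.463\cdot0.094<0.044\qquad\text{and}\qquad0.463\cdot0.08<0.039,$$
every replacement that changes a graph strictly increases $\mathbb Ep(D)$.

*Step 3: the bipartite case.* Once all colours are complete bipartite, encode colour $c$ by $\chi_c:V\to\{\pm1\}$, and put $\chi_S=\prod_{c\in S}\chi_c$. Then
$$12-D(x,x')=(12-s/2)+\tfrac12\sum_c\chi_c(x)\chi_c(x').$$
All coefficients in (12) are positive, and $12-s/2\ge0$. Expanding therefore gives
$$\mathbb Ep(D)=B(p)-\sum_{1\le|S|\le6}a_S(\mathbb E\chi_S)^2$$
with every $a_S>0$.

The original optimal template has $B(p)\le Q=\mathbb Ef(D)\le\mathbb Ep(D)$. So no graph was changed in Step 2, the measure $\mu$ is 6-wise uniform, and all distances lie in $Z$. The template is $p$-tight, which completes the proof of Theorem 3. ∎
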